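\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{{\bf R}}
\newcommand{\Tr}{\operatorname{Trace}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\OO}{{\cal O}}
\newcommand{\pf}{\noindent{\it Proof.}\ \ }
\newcommand{\qed}{\ {\bf q.e.d.}\medskip}

\begin{document}
\title{Closed surfaces with constant anisotropic mean curvature\\ for every Wulff shape and every genus greater than one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every smooth, uniformly convex anisotropic surface energy in $\R^3$ has, for each $g\ge 2$, infinitely many closed immersed surfaces of genus $g$ with constant anisotropic mean curvature. The energy is not assumed to have any symmetry or to be close to the area.
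\end{abstract}

\section{Introduction}

Let $\gamma$ be a positive $C^\infty$ function on the unit sphere $S^2$. The anisotropic energy of an oriented immersed surface $X:\Sigma\to\R^3$ with unit normal $\nu$ is
$${\cal F}[X]=\int_\Sigma\gamma(\nu)\,d\Sigma .$$
The {\it convexity condition} requires that $A:=D^2\gamma+\gamma I$ be positive definite everywhere on $S^2$. The map $\chi:=D\gamma+\gamma\nu$ then parameterizes an ovaloid $W$, the {\it Wulff shape}. The anisotropic mean curvature of $X$ is
$$\Lambda:=-\Tr_\Sigma d(\chi\circ\nu).$$
The volume constrained critical points of ${\cal F}$ are the surfaces with constant anisotropic mean curvature (CAMC). With its outer normal, $W$ has $\Lambda\equiv-2$.

Three theorems say that a closed CAMC surface is homothetic to $W$ if it has one further property. The property may be stability (Palmer \cite{P}), embeddedness (He, Li, Ma and Ge \cite{HLMG}) or genus zero (Koiso and Palmer \cite{KP}). Behind these results lies the anisotropic form of Hopf's problem: for a given $\gamma$, is there any closed CAMC surface besides the Wulff shape? We will show that there always is.

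\begin{theorem}\label{main}
Let $\gamma$ satisfy the convexity condition and let $g\ge2$. Then there is a sequence of smooth immersions of the closed oriented surface of genus $g$ into $\R^3$ which have $\Lambda\equiv-2$ and whose diameters tend to infinity.
\end{theorem}

For $\gamma\equiv1$, Hopf's problem was solved by Wente \cite{We} in genus one. Kapouleas constructed examples of genus $g\ge3$ from spheres and Delaunay surfaces \cite{K1}, and later reached genus two by fusing Wente tori \cite{K2}. Another construction for $g\ge 3$ is due to Jleli and Pacard \cite{JP}. A linear map carries these results over to ellipsoidal Wulff shapes. We know of no earlier closed examples for any other $W$ under the convexity condition. Complete noncompact examples include the cylinders, see \cite{GMT}, and, for axially symmetric $W$, surfaces of Delaunay and of helicoidal type \cite{KP1,KuP}. Jikumaru and Koiso \cite{JK} found closed, piecewise smooth examples for certain $\gamma$ which violate the convexity condition. De Philippis and De Rosa \cite{DD} obtained CAMC surfaces by min-max, but in closed three-manifolds. Our method does not produce tori, and genus one is left open.

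The surfaces consist of two copies of $W$ joined by $g+1$ long, almost coincident chains of copies of $W$ and small necks. Of these chains, $g$ are of unduloid type and one is of nodoid type. On each terminal copy of $W$, the $g+1$ necks cluster near a single point, where they form an affine regular polygon together with its center. This clustering allows the forces to balance for an arbitrary $W$. For $\gamma\equiv1$, it also gives genus two without the use of Wente tori. The direction of the chains and the angular positions of the two polygons are not prescribed; they are selected by a variational argument.

Several ideas are taken from earlier work. The balancing of long Delaunay pieces is due to Kapouleas \cite{K1}, and the flux is the anisotropic version of that in \cite{KKS}. Spheres are joined by catenoids with the help of Green's functions in, for example, \cite{BM}. The logarithmic interaction of nearby necks is familiar from Traizet's work \cite{T}, and the centered polygon is a classical configuration of point vortices \cite{Aref}. The reduction to finite dimensions is of Lyapunov--Schmidt type, and the topological lemma is an elementary case of the method of Conley and Zehnder \cite{CZ}. To obtain the necks themselves, we use the index argument by which Koiso and Palmer \cite{KP} proved uniqueness in genus zero.

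\section{Anisotropic Catenoids}

Functions on $S^2$ are extended to be positively homogeneous of degree one, and $d\omega$ is the area element of $S^2$. For a function $q$ on a domain in $S^2$, put $Q:=D^2q+qI$ and $X_q:=Dq+q\nu$. Since $dX_q=Q$, the map $X_q$ is an immersion wherever $\det Q\ne0$. We orient it by its normal $\nu$. Then $d\Sigma=|\det Q|\,d\omega$ and
\begin{equation}\label{L}
\Lambda=-\frac{Lq}{\det Q},\qquad Lq:=\Tr\bigl((\cof A)Q\bigr)=\dv\bigl((\cof A)Dq\bigr)+(\Tr A)\,q .
\end{equation}
Here $\cof A=(\det A)A^{-1}$, which is divergence free by the Codazzi equation. The operator $L$ is elliptic and self-adjoint, and it annihilates the linear functions $a\cdot\nu$.

Suppose that either $q=\gamma$, or $Lq=0$ and $\det Q<0$. In both cases $\Lambda$ is constant, and differentiating (\ref{L}) shows that a variation of $X_q$ with normal component $u$ satisfies
\begin{equation}\label{jac}
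\dot\Lambda\,d\Sigma=Lu\,d\omega .
\end{equation}
So one operator will govern the deformations of both the Wulff shapes and the necks.

Fix a unit vector $e$ and let $\Pi:=e^\perp$. For $s=\pm1$ and $y\in\Pi$, write $\underline q(y):=q(se+y)$. In the coordinate $y$, the quadratic form $Q$ is a positive multiple of the Hessian of $\underline q$, and
\begin{equation}\label{leg}
X_q=\nabla\underline q+(\underline q-y\cdot\nabla\underline q)\,se .
\end{equation}
The following lemma is the index estimate of \cite{KP}, applied to $L$.

\begin{lemma}\label{index}
Let $Lq=0$ on a connected open subset of $S^2$, with $q$ not linear. Then the zeros of $Q$ are isolated, $\det Q<0$ elsewhere, and the eigendirection field of the positive eigenvalue of $Q$ has negative index at each zero.
\end{lemma}

\pf Since $\Tr(A^{-1}Q)=0$, the form $Q$ is either zero or indefinite. Center the coordinate $y$ at a zero, and subtract a linear function from $q$ so that the $2$-jet of $\underline q$ vanishes there. By unique continuation \cite{Ar}, $\underline q$ does not vanish to infinite order. Its first nonzero Taylor term $P$ has degree $N\ge3$ and solves the equation with frozen coefficients. After a linear change of coordinates, $P={\rm Re}\,\zeta^N$ with $\zeta\in{\bf C}$.

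The eigenvalues of $D^2P$ are $\pm N(N-1)|\zeta|^{N-2}$, while $D^2\underline q-D^2P=\OO(|\zeta|^{N-1})$. Hence the zero is isolated, and near it $Q$ is positive on the positive eigendirection of $D^2P$. This direction field has index $-(N-2)/2$. The directions on which an indefinite form is positive make up an interval, so all direction fields on which $Q$ is positive have the same index.\qed

The indices of a direction field on $S^2$ add up to $2$, so we recover a classical result of Hilbert.

\begin{cor}\label{ker}
Every smooth solution of $Lu=0$ on all of $S^2$ is linear.
\end{cor}

For $s=\pm1$ and $x\in\Pi$, set
$$A_s:=A(se),\qquad c_s:=(\det A_s)^{-1/2},\qquad |x|_s:=(x\cdot A_s^{-1}x)^{1/2}.$$
Then $\dv(A_s\nabla(c_s\log|x|_s))$ is $2\pi$ times the Dirac mass at $0$. The {\it $s$-graph} of a function $z$ on a domain in $\Pi$ is the surface $x\mapsto x+z(x)\,se$, oriented so that $\nu\,d\Sigma=(se-\nabla z)\,dx$. It satisfies
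\begin{equation}\label{graph}
\Lambda=\dv D\Phi_s(\nabla z),\qquad \Phi_s(p):=\gamma(se-p),\qquad D^2\Phi_s(0)=A_s .
\end{equation}
Near the origin, $W-\chi(se)$ is the $s$-graph of a smooth function $w_s=-\frac12|x|_s^2+\OO(|x|^3)$.

From now on, expansions in $x$ or $y$ may be differentiated: at distance $\rho$ from the center of the expansion, a remainder $\OO(R)$ has $k$-th derivatives $\OO(R\rho^{-k})$.

\begin{prop}\label{cat}
There is a solution $q$ of $Lq=0$ on $S^2\setminus\{\pm e\}$ which satisfies, near $se$,
\begin{equation}\label{green}
\underline q(y)=c_s\log|A_sy|_s+b_s+\OO(|y|^{1/2})
\end{equation}
with constants $b_s$. The map ${\cal C}:=X_q$ is an immersion with $\Lambda\equiv0$. Its end at $se$ is the $s$-graph, over a neighborhood of infinity, of a function
\begin{equation}\label{end}
-c_s\log|x|_s+{\rm const}+\OO(|x|^{-1/2}).
\end{equation}
The function $q$ and the constants depend smoothly on $e$, and the estimates are uniform in $e$.
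\end{prop}

\pf Using a cutoff, choose $q_0$ smooth away from $\pm e$ with $\underline{q_0}=c_s\log|A_sy|_s$ near $se$. This logarithm is $2\pi$ times a fundamental solution of $\dv((\cof A_s)\nabla\,\cdot\,)$. Therefore
$$Lq_0=2\pi(\delta_e+\delta_{-e})+E,\qquad E=\OO(|y|^{-1}).$$
Both $Lq_0$ and $\delta_e+\delta_{-e}$ annihilate linear functions, and so $E$ does too. By Corollary \ref{ker}, the equation $Lv=-E$ has a unique solution $v\in W^{2,4/3}\subset C^{0,1/2}$ orthogonal to the linear functions. Put $q:=q_0+v$. Interior estimates for $v-v(se)$ on small annuli give (\ref{green}).

If we rotate $e$ to a fixed position, then $L$ and $E\in L^{4/3}$ depend smoothly on the rotation. This gives the smooth dependence and the uniformity.

By (\ref{green}), near $se$ the form $Q$ is indefinite, and it is positive on the tangents to the ellipses $|A_sy|_s={\rm const}$. Its positive eigendirection thus has index $+1$ at each of $\pm e$. The remaining indices add up to zero, so $Q$ has no zeros by Lemma \ref{index}. Hence ${\cal C}$ is an immersion, and $\Lambda\equiv0$ by (\ref{L}).

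By (\ref{leg}), the $\Pi$ component of ${\cal C}$ near $se$ is
$$x=c_s\frac{A_sy}{y\cdot A_sy}+\OO(|y|^{-1/2}).$$
Composing with the inverse of the leading term gives a map $y+\OO(|y|^{3/2})$. So $y\mapsto x$ takes a punctured neighborhood of $0$ diffeomorphically onto a neighborhood of infinity, and $|x|_s|A_sy|_s=c_s+\OO(|y|^{1/2})$. Now (\ref{end}) follows from (\ref{leg}) and (\ref{green}).\qed

For every real $m\ne0$, including negative $m$, the surface $m\,{\cal C}=X_{mq}$ has the same normal as ${\cal C}$ and has $\Lambda\equiv0$.

\section{Chains of Wulff Shapes}

In this section we build a family of approximate solutions, and we correct them up to a finite dimensional error. All estimates will be independent of the lengths of the chains.

We write $\hat\nu\in S^2$ for the parameter on $W$ and on ${\cal C}$. By interpolating between $\hat\nu$ and $\pm e$, fix a smooth map $V:S^2\to\R^3$ such that $V\cdot\hat\nu>0$ everywhere, $V=\hat\nu$ where $|\hat\nu\cdot e|\le1/4$, and $V=se$ where $s\hat\nu\cdot e\ge1/2$. Also fix a smooth function $\beta\ge0$ of $\hat\nu\cdot e$, not identically zero, with support in $|\hat\nu\cdot e|<1/4$.

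For small $\tau>0$, a {\it neck} and a {\it bubble} of weight $\bar m$ are, respectively, the maps
$$\tau\bar m\,{\cal C}\qquad\mbox{and}\qquad \chi-\tau\bar m\,\frac{q}{V\cdot\hat\nu}\,V .$$
Both will be called {\it pieces}. A bubble of weight zero is $W$.

Let $n\ge2$, and set
$$n_0:=n+1,\quad \bar m_0:=-g,\qquad\qquad n_i:=n,\quad\bar m_i:=1\quad(1\le i\le g).$$
We take two {\it terminal} bubbles of weight zero. They are joined by $g+1$ chains, each running from the first to the second. The $i$-th chain is an alternating sequence of $n_i$ necks and $n_i-1$ bubbles, all of weight $\bar m_i$.

A {\it junction} $j$ is a pair formed by a neck and an adjacent bubble. We denote its chain by $i(j)$ and write $\bar m_j:=\bar m_{i(j)}$. Its sign is $s_j=+1$ if the bubble precedes the neck, and $s_j=-1$ otherwise. The junctions with a given bubble and a given sign form a {\it site}. There are two terminal sites, with $g+1$ junctions each. Every other site has one junction, which we call {\it simple}. At every site,
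\begin{equation}\label{bal}
\textstyle\sum_j\bar m_j=\bar m:=\mbox{the weight of the bubble}.
\end{equation}

To each junction we assign parameters $m_j\in\R$ and $\xi_j\in\Pi$. Given a constant $K$ and a small $\delta>0$, we require
\begin{equation}\label{adm}
0<\tau<\delta^4,\qquad|m_j-\bar m_j|<\delta,\qquad|\xi_j|<K,\qquad|\xi_j-\xi_l|>1/K ,
\end{equation}
the last for distinct junctions of one site. Constants denoted by $C$ or implied by $\OO$ depend only on $\gamma$, $g$ and $K$. We put
$$x_j:=\sqrt\tau\,\xi_j,\qquad \ell:=\log(1/\tau).$$

Choose $r_0>0$, independent of $e$, so small that $w_s$ is defined for $|x|\le2r_0$, the ends of each $\bar m_i{\cal C}$ are graphs over $|x|\ge1/(2r_0)$, and $s\hat\nu\cdot e\ge1/2$ on all of these graphs. The {\it core} of a neck is what remains when the two graphs over $|x|>\tau/r_0$ are removed. The core of a bubble is what remains when the graph over $|x|<r_0$ is removed at each of its sites. At a site of sign $s$, the cores will be connected by an $s$-graph, translated by $\chi(se)$, over the {\it plate}
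$$\{x\in\Pi:\ |x|\le r_0,\ \ |x-x_j|\ge\tau/r_0\mbox{ for all $j$ in the site}\}.$$

We compare three height functions on a plate. Sums run over the junctions of the site. Near $se$ we have $q/(V\cdot\hat\nu)=\underline q(y)$, and the graph coordinate on $W$ is $x=A_sy+\OO(|y|^2)$. So the bubble has height
$$z_b=w_s-\tau\bar m\bigl(c_s\log|x|_s+b_s+\OO(|x|^{1/2})\bigr).$$
Translate the neck of the junction $j$ by
\begin{equation}\label{T}
T_j:=\chi(se)+x_j+h_j\,se ,
\end{equation}
with $h_j$ as below. By (\ref{end}), there is a constant $b_j'$ such that its end at $se$ has height
$$z_j=h_j+\tau\Bigl(-\bar m_jc_s\log\frac{|x-x_j|_s}{\tau}+b'_j+\OO\bigl((\tau/|x-x_j|)^{1/2}\bigr)\Bigr).$$
Between the bubble and the necks we use
$$z_*:=w_s-\tau\bar mb_s-\tau c_s\textstyle\sum_jm_j\log|x-x_j|_s .$$
The constant terms of $z_j$ and $z_*$ match if we define
$$h_j:=w_s(x_j)-\tau\bar mb_s-\tau b_j'-\tau c_s\Bigl(m_j\log\tau+\sum_{l\ne j}m_l\log|x_j-x_l|_s\Bigr).$$
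In particular,
\begin{equation}\label{h}
h_j=\tau\ell\,c_s\Bigl(m_j+\frac12\sum_{l\ne j}m_l\Bigr)+\OO(\tau),
\end{equation}
and the first derivatives of the remainder with respect to the $m_l$ and $\xi_l$ are also $\OO(\tau)$.

By (\ref{bal}), (\ref{adm}) and the choice of $h_j$, both $z_b-z_*$ on the annulus $\delta\le|x|\le2\delta$ and $z_j-z_*$ on the annulus $\tau/\delta\le|x-x_j|\le2\tau/\delta$ are
\begin{equation}\label{match}
\tau\,\OO\bigl(\delta^{1/2}+\delta\log(1/\delta)+\sqrt\tau/\delta\bigr)=\OO(\tau\delta^{1/2}).
\end{equation}
Let $z$ equal $z_b$ outside the first annulus, $z_j$ inside the annulus around $x_j$, and $z_*$ between the annuli. On each annulus, interpolate with a rescaling of a fixed cutoff function.

The cores and plates form a closed oriented surface $\Sigma$ of genus $g$. It carries an immersion $X$ which is defined locally up to translation. To be precise, let $\Gamma_j$ be the curve over the circle $|x-x_j|=\sqrt\tau/(3K)$. These curves cut $\Sigma$ into parts $\Sigma_k$, one for each piece $k$. Let $X_k$ be the immersion of $\Sigma_k$ which agrees on the core with the untranslated piece. Then
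\begin{equation}\label{jump}
X_{\rm bubble}=X_{\rm neck}+T_j\qquad\mbox{along }\Gamma_j .
\end{equation}
Translates of the $X_k$ fit together to give a smooth immersion of $\Sigma$ exactly when
\begin{equation}\label{per}
P_0=P_1=\dots=P_g,\qquad\mbox{where}\quad P_i:=\sum_{i(j)=i}s_jT_j .
\end{equation}

Extend $V$ from the cores to $\Sigma$ by setting $V=se$ on the plates. We deform $X$ to $X+\phi V$, where $\phi$ is a function on $\Sigma$. This preserves (\ref{jump}). A subscript $\phi$ will refer to the deformed surface. With $dS:=(V\cdot\nu)\,d\Sigma$, define an operator ${\cal N}$ by
$${\cal N}(\phi)\,dS=(\Lambda_\phi+2)(V\cdot\nu_\phi)\,d\Sigma_\phi ,$$
and let $J$ be its linearization at $0$. On a plate,
$${\cal N}(\phi)=\dv D\Phi_s(\nabla z+\nabla\phi)+2,\qquad J\phi=\dv\bigl(D^2\Phi_s(\nabla z)\nabla\phi\bigr).$$

Set $r:=\min_j|x-x_j|$ on the plates, $r:=\tau$ on the neck cores and $r:=1$ on the bubble cores. Let $\sigma:=r+\tau/r$. Since $\sigma\ge\sqrt\tau$, on the plates we have
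\begin{equation}\label{dz}
|x|\le C\sigma,\qquad|D^kz|\le C_k\,\sigma r^{1-k}\quad(k\ge1).
\end{equation}
Each point of $\Sigma$ has a neighborhood which, magnified by $1/r$, is a disc of fixed size and uniformly bounded geometry. Using H\"older norms on these magnified discs, define
$$\|\phi\|:=\sup_\Sigma|\phi|_{C^{2,1/2}},\qquad\|H\|_*:=\sup_\Sigma\ r^2\sigma^{-1/4}|H|_{C^{0,1/2}} .$$

\begin{lemma}\label{err}
For small $\delta$, $\|{\cal N}(0)\|_*\le C\delta^{1/4}\tau$. There is also a constant $\epsilon_0>0$ such that
$$\|D^2{\cal N}(\phi)[\phi_1,\phi_2]\|_*\le C\tau^{-1}\|\phi_1\|\,\|\phi_2\|\qquad\mbox{if }\|\phi\|\le\epsilon_0\tau .$$
\end{lemma}

\pf Where $X$ coincides with a neck, ${\cal N}(0)=2$, $r\le\tau/\delta$ and $\sigma\ge\delta$. Where it coincides with a bubble, $r\ge\delta/2$, and the term of first order in $\tau$ vanishes by (\ref{jac}), so ${\cal N}(0)=\OO(\tau^2r^{-3})$. Since $\tau<\delta^4$, both regions contribute at most $C\delta\tau$ to the norm.

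On the rest of a plate, $\sigma\le C\delta$. Write $a:=D^2\Phi_s$ and $Y:=z_*-w_s$. Since $\Tr(A_sD^2Y)=0$, the graph of $z_*$ has
\begin{align*}
\Lambda+2&=\Tr\bigl((a(\nabla z_*)-a(\nabla w_s))D^2w_s\bigr)+\Tr\bigl((a(\nabla z_*)-A_s)D^2Y\bigr)\\
&=\OO(\tau\sigma r^{-2}).
\end{align*}
This contributes $C\delta^{3/4}\tau$. By (\ref{match}), the interpolation adds $\OO(\tau\delta^{1/2}r^{-2})$ on annuli where $\sigma$ is comparable to $\delta$. This contributes $C\delta^{1/4}\tau$.

On the cores, the second estimate follows by scaling. On a plate, ${\cal N}(\phi)=\Tr(a(\nabla(z+\phi))D^2(z+\phi))+2$, with $|\nabla(z+\phi)|\le C$ and $|D^2(z+\phi)|\le C/r$. Its second derivative is therefore bounded, in the magnified H\"older norm, by $Cr^{-3}\|\phi_1\|\,\|\phi_2\|$. Finally, $\tau/r\le C\sigma^{1/4}$.\qed

Define $\psi_k:\Sigma\to\R^3$ by $\psi_k\,dS=\beta\hat\nu\,d\omega$ on the core of the piece $k$, and $\psi_k=0$ elsewhere. We exclude translations of the individual pieces by requiring
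\begin{equation}\label{orth}
\int_\Sigma\phi\,\psi_k\,dS=0\qquad\mbox{for all }k .
\end{equation}

\begin{lemma}\label{lin}
Let $\delta$ be small. For each $H\in C^{0,1/2}(\Sigma)$ there are a unique $\phi$ satisfying {\rm(\ref{orth})} and unique vectors $\lambda_k\in\R^3$ with $J\phi=H+\sum\lambda_k\cdot\psi_k$. Moreover,
$$\|\phi\|+\max_k|\lambda_k|\le C\|H\|_* .$$
\end{lemma}

\pf The problem is Fredholm of index zero, so it suffices to prove the estimate. By the local Schauder estimates, we need only bound $\sup|\phi|+\max|\lambda_k|$. If there is no such bound, we find a sequence of data with $\delta\to0$, and with $n$ and $e$ arbitrary, along which
$$\sup|\phi|+\max|\lambda_k|=1,\qquad\|H\|_*\to0 .$$
We may assume that $e$ converges.

Select any one piece from each surface of the sequence. The region where $X$ coincides with this piece is parameterized by domains which exhaust $S^2$ minus one or both of $\pm e$. On a subsequence, $\lambda_k\to\lambda$, and $(V\cdot\hat\nu)\phi$ converges locally in $C^2$ to a bounded function $u$. By (\ref{jac}) and (\ref{orth}),
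$$Lu=\beta\,\lambda\cdot\hat\nu,\qquad\int_{S^2}u\,\beta\hat\nu\,d\omega=0 .$$
(On a neck, $J\phi\,dS$ also contains twice the variation of $(V\cdot\nu)d\Sigma$. On compact sets this is $\OO(\tau)\,d\omega$, so it disappears in the limit.)

Since $u$ is bounded, its singularities are removable. Integrating the equation against $\lambda\cdot\hat\nu$ gives $\lambda=0$. By Corollary \ref{ker}, $u$ is linear, and then the integral condition gives $u=0$. The pieces were selected arbitrarily. It follows that $\max|\lambda_k|\to0$, and that for each fixed $\epsilon>0$, $\phi\to0$ uniformly on the cores and on $\{\sigma\ge\epsilon\}$.

It remains to treat the set $\{\sigma\le\epsilon\}$, which for small $\epsilon$ lies in the interior of the plates. There $\psi_k=0$, $J$ has no zeroth order term, and by (\ref{dz}),
$$J=\Tr(A_sD^2)+\OO(\sigma)D^2+\OO(\sigma/r)\nabla .$$
On a plate, consider the uniformly bounded function
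$$B:=\sum_j\bigl(\rho_j^{1/4}+(\tau/\rho_j)^{1/4}\bigr),\qquad\rho_j:=|x-x_j|_s .$$
Since $\Tr(A_sD^2\rho_j^t)=t^2\rho_j^{t-2}$, we have $\Tr(A_sD^2B)\ge C^{-1}\sigma^{1/4}r^{-2}$. Also $r|\nabla B|+r^2|D^2B|\le C\sigma^{1/4}$. For a sufficiently small fixed $\epsilon$, it follows that $JB\ge C^{-1}\sigma^{1/4}r^{-2}$ on $\{\sigma\le\epsilon\}$. The Maximum Principle, applied to $\pm\phi+C\|H\|_*B$, gives
$$\sup_{\sigma\le\epsilon}|\phi|\le\sup_{\sigma=\epsilon}|\phi|+C\|H\|_*\to0 .$$
This contradicts the normalization.\qed

\begin{prop}\label{solve}
Let $\delta$ be sufficiently small, depending only on $\gamma$, $g$ and $K$. For all $n$, $e$ and all parameters satisfying {\rm(\ref{adm})}, there are a smooth function $\phi$ satisfying {\rm(\ref{orth})} and vectors $\lambda_k$ such that
\begin{equation}\label{eq}
{\cal N}(\phi)=\sum_k\lambda_k\cdot\psi_k,\qquad\|\phi\|\le C\delta^{1/4}\tau .
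\end{equation}
They depend smoothly on $e$, $\tau$, $(m_j)$ and $(\xi_j)$.
\end{prop}

\pf Write the equation as
$$J\phi=-{\cal N}(0)-\bigl({\cal N}(\phi)-{\cal N}(0)-J\phi\bigr)+\sum\lambda_k\cdot\psi_k .$$
By Lemmas \ref{err} and \ref{lin}, this is the fixed point equation of a contraction of the ball $\|\phi\|\le\epsilon_1\tau$, for a small fixed $\epsilon_1$ and all small $\delta$. The fixed point satisfies the stated bound, and it is smooth by elliptic regularity. It lies well inside the ball, and the linearized problem there is invertible. Identify the surfaces belonging to nearby parameters by a smooth family of diffeomorphisms. Smooth dependence then follows from uniqueness and the Implicit Function Theorem.\qed

\section{Fluxes}

From now on $X$, $X_k$, $\nu$ and $\Lambda$ refer to the surface corrected by Proposition \ref{solve}, and we abbreviate $\chi\circ\nu$ to $\chi$. Note that $\Lambda=-2$ outside the cores. The vector valued one-form $\alpha:=(\chi-X)\times dX$ satisfies
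\begin{equation}\label{dalpha}
d\alpha=-(\Lambda+2)\,\nu\,d\Sigma .
\end{equation}
Orient $\Gamma_j$ as a boundary curve of the part containing the neck, and define
$$f_j:=\oint_{\Gamma_j}\alpha,\qquad a_j:=\oint_{\Gamma_j}X\times dX .$$
Neither integral changes when $X$ is translated. We call $f_j$ the {\it flux} at $j$.

\begin{lemma}\label{force}
Let $\delta$ be small. If the fluxes at the junctions of the piece $k$ add up to zero, then $\lambda_k=0$.
\end{lemma}

\pf By (\ref{dalpha}), Stokes' Theorem and (\ref{eq}),
$$0=\int_{\Sigma_k}(\Lambda+2)\,\nu\,d\Sigma=\int_{S^2}\beta\,(\lambda_k\cdot\hat\nu)\,\frac{\nu}{\hat\nu\cdot\nu}\,d\omega .$$
On the support of $\beta$ we have $\nu=\hat\nu+\OO(\delta^{1/4})$, and the matrix $\int\beta\,\hat\nu\otimes\hat\nu\,d\omega$ is positive definite.\qed

The fluxes are the derivatives of the following smooth function of the parameters:
$${\cal E}:=\sum_k\int_{\Sigma_k}\Bigl(\gamma(\nu)-\frac23X_k\cdot\nu\Bigr)d\Sigma-\frac13\sum_jT_j\cdot a_j .$$

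\begin{lemma}\label{var}
For every variation of the parameters which fixes $e$ and $\tau$,
\begin{equation}\label{dE}
\dot{\cal E}=\sum_jf_j\cdot\dot T_j .
\end{equation}
At a point where all $\lambda_k$ vanish, {\rm(\ref{dE})} holds for all variations of the parameters.
\end{lemma}

\pf Integration by parts shows that the variation of the integral over $\Sigma_k$ is
$$-\int_{\Sigma_k}(\Lambda+2)\dot X_k\cdot\nu\,d\Sigma-\oint_{\partial\Sigma_k}\dot X_k\cdot\Bigl(\bigl(\chi-\tfrac23X_k\bigr)\times dX\Bigr).$$
Along $\Gamma_j$, write $X_{\rm neck}=Y$ and $X_{\rm bubble}=Y+T_j$. Since $\dot a_j=2\oint\dot Y\times dY$, the two boundary terms on $\Gamma_j$ add up to
$$\frac23\,T_j\cdot\oint\dot Y\times dY+\dot T_j\cdot\oint\bigl(\chi-\tfrac23Y\bigr)\times dY=f_j\cdot\dot T_j+\frac13\bigl(T_j\cdot\dot a_j+\dot T_j\cdot a_j\bigr).$$
So it suffices to show that the surface integrals vanish. This is clear if all $\lambda_k$ are zero. If $e$ and $\tau$ are fixed, then $\dot X_k=\dot\phi V$ on the core. The surface integral is then $\lambda_k\cdot\int\dot\phi\,\beta\hat\nu\,d\omega$, which vanishes by (\ref{orth}).\qed

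We next compute the fluxes. To a site of sign $s$ we associate the function
$$U:=\frac12\sum_jm_j|\xi_j|_s^2+c_s\sum_{j<l}m_jm_l\log|\xi_j-\xi_l|_s .$$
A superscript $\Pi$ denotes orthogonal projection onto $\Pi$.

\begin{prop}\label{flux}
Fix a small $\delta$. As $\tau\to0$,
$$f_j\cdot s_je=2\pi\tau\bigl(m_j+o(1)\bigr),\qquad f_j^\Pi=2\pi\tau^{3/2}\bigl(\nabla_{\xi_j}U+o(1)\bigr),$$
uniformly in $n$, $e$, $j$ and the parameters satisfying {\rm(\ref{adm})}.
\end{prop}

\pf Over the plate, the surface is the $s$-graph of $\tilde z:=z+\phi$. Put
$$\Psi(p):=\Phi_s(p)-\Phi_s(0)-D\Phi_s(0)p=\tfrac12\,p\cdot A_sp+\OO(|p|^3),$$
so that $\Lambda=\dv D\Psi(\nabla\tilde z)$. Let $\Delta\subset\Pi$ be the disc bounded by the projection of $\Gamma_j$, and let ${\bf n}$ be its outer normal. Extend $\tilde z$ smoothly from a neighborhood of $\partial\Delta$ to $\Delta$, and integrate (\ref{dalpha}) over the graph of the extension. For $b\in\Pi$, this gives
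\begin{align*}
f_j\cdot se&=-\oint_{\partial\Delta}D\Psi(\nabla\tilde z)\cdot{\bf n}-2\,{\rm area}(\Delta),\\
f_j\cdot b&=\oint_{\partial\Delta}\Bigl(\partial_b\tilde z\ D\Psi(\nabla\tilde z)-\bigl(\Psi(\nabla\tilde z)-2\tilde z\bigr)b\Bigr)\cdot{\bf n}.
\end{align*}
Adding a constant to $\tilde z$ changes neither expression.

It is enough to consider a sequence with $\tau\to0$ along which $e$ and the parameters of the site converge. Put $x=\sqrt\tau\,\xi$. Up to additive constants, $z/\tau$ converges smoothly on compact subsets of $\Pi\setminus\{\xi_l\}$ to
$$Z(\xi):=-\tfrac12|\xi|_s^2-c_s\textstyle\sum_lm_l\log|\xi-\xi_l|_s .$$
By (\ref{eq}), a subsequence of $\phi/\tau$ converges there, locally in $C^2$, to a bounded function $\phi_\infty$. The equation $\Lambda=-2$ becomes $\Tr(A_sD^2(Z+\phi_\infty))=-2$ in the limit, and hence $\Tr(A_sD^2\phi_\infty)=0$. The singularities of $\phi_\infty$ are removable, so $\phi_\infty$ is constant by Liouville's Theorem.

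It follows that $\tau^{-1}f_j\cdot se\to2\pi m_j$ and that
$$\tau^{-3/2}f_j\cdot b\to\oint\Bigl(\partial_bZ\,A_s\nabla Z-\bigl(\tfrac12\nabla Z\cdot A_s\nabla Z-2Z\bigr)b\Bigr)\cdot{\bf n},$$
where the integral is over a circle centered at $\xi_j$. The vector field is divergence free away from the $\xi_l$, so we may let the radius tend to zero.

Write $Z=Z'+Z''$ with $Z'':=-c_sm_j\log|\xi-\xi_j|_s$, and let $p:=\nabla Z'(\xi_j)$. The terms of the integrand which are quadratic in $\nabla Z''$ are odd under reflection in $\xi_j$, so they integrate to zero. The terms without $\nabla Z''$ vanish in the limit. What remains is
$$(p\cdot b)\oint A_s\nabla Z''\cdot{\bf n}+\oint\Bigl((b\cdot\nabla Z'')(A_sp\cdot{\bf n})-(A_sp\cdot\nabla Z'')(b\cdot{\bf n})\Bigr).$$
The second integral is a multiple of $\oint dZ''=0$. The first term equals $-2\pi m_j\,p\cdot b=2\pi\,b\cdot\nabla_{\xi_j}U$.\qed

\section{Proof of Main Result}

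We must choose the parameters so that all $\lambda_k$ vanish and (\ref{per}) holds. Two lemmas will be needed.

Identify $\Pi$ with ${\bf C}$ by means of an orthonormal frame. At a terminal site, label the junctions by their chains and substitute $\xi_i=(c_sA_s)^{1/2}\zeta_i$. If $m_i=\bar m_i$, then $U=c_sU_0+{\rm const}$, where
$$U_0(\zeta):=\frac12\sum_{i=0}^g\bar m_i|\zeta_i|^2+\sum_{i<l}\bar m_i\bar m_l\log|\zeta_i-\zeta_l| .$$
This function does not depend on $\gamma$, and it is invariant under rotations of ${\bf C}$.

\begin{lemma}\label{poly}
Let $g\ge2$. The point $\zeta^*\in{\bf C}^{g+1}$ given by
$$\zeta^*_0=0,\qquad\zeta^*_k=\sqrt{(g+1)/2}\ \exp(2\pi\sqrt{-1}\,k/g)\quad(1\le k\le g)$$
is a critical point of $U_0$. The kernel of the Hessian there is $\R\sqrt{-1}\,\zeta^*$.
\end{lemma}

The computation is given in the Appendix. We denote by $E^+$ and $E^-$ the positive and negative spectral subspaces of this Hessian.

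\begin{lemma}\label{top}
Let $M$ be a closed manifold, and let $B_1,\dots,B_N$ be closed Euclidean balls centered at $0$, with variables $v_1,\dots,v_N$. Let ${\cal G}$ be smooth on a neighborhood of $M\times\prod B_a$. Suppose that, for each $a$, the radial derivative $v_a\cdot\nabla_{v_a}{\cal G}$ is either everywhere positive or everywhere negative on the face $\{v_a\in\partial B_a\}$. Then ${\cal G}$ has a critical point in the interior of $M\times\prod B_a$.
\end{lemma}

\pf There are no critical points on the faces. Suppose there are none at all. Then every trajectory of $-\nabla{\cal G}$, for a product metric, leaves $M\times\prod B_a$ in finite time. Let $B^-$ be the product of the balls for which the sign is negative. The flow points strictly inward on the positive faces and strictly outward on the negative ones. So a trajectory leaves exactly when its $B^-$ component first reaches $\partial B^-$, and the exit time depends continuously on the initial point.

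Fix the other components of the initial point. The $B^-$ component of the exit point then defines a retraction of $B^-$ onto $\partial B^-$, which is impossible.\qed

\noindent{\it Proof of Theorem \ref{main}.}\ \ For large $n$, define $\tau=\tau(e)\in(0,1/3)$ by
\begin{equation}\label{tau}
\tau\log(1/\tau)=\frac{\gamma(e)+\gamma(-e)}{(c_++c_-)\bigl(n+g(n+1)\bigr)} .
\end{equation}
This is a smooth function of $e$ which tends to zero uniformly as $n\to\infty$.

Let $M:=SO(3)\times S^1\times S^1$. A point of $M$ consists of a frame, which determines $e$ and the identification $\Pi={\bf C}$, and two angles $\theta_+,\theta_-$. For a small $\kappa>0$, we introduce four groups of variables, each variable ranging over a ball.

\begin{enumerate}
\item[(i)] For the terminal site of sign $s$, take $v_s^+\in E^+$ and $v_s^-\in E^-$ with $|v_s^\pm|\le\kappa$. At this site, set
$$\xi_i:=(c_sA_s)^{1/2}\zeta_i,\qquad\zeta:=\exp(\sqrt{-1}\,\theta_s)\,(\zeta^*+v_s^++v_s^-).$$
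\item[(ii)] Take $u\in\R^g$ with $|u|\le\kappa^2$, and $\eta\in\Pi^g$ with $\sum\eta_i=0$ and $|\eta|\le\kappa^2$. Put $\mu_i:=1+u_i$ for $i\ge1$, $\mu_0:=-\sum_{i\ge1}\mu_i$ and $\eta_0:=0$. Define
$$F_i:=2\pi(\tau\mu_ie+\tau^{3/2}\eta_i),\qquad\mbox{so that}\quad\sum_{i=0}^gF_i=0 .$$
\item[(iii)] For each simple junction, take $v_j\in\Pi$ with $|v_j|\le\kappa^3$, and set $\xi_j:=s_jA_{s_j}\eta_{i(j)}+v_j$.
\item[(iv)] For each site, take a real vector $p=(p_j)$, indexed by its junctions, with $|p|\le\kappa^4$. Set $m_j:=\mu_{i(j)}+p_j$.
\end{enumerate}

The constants are chosen in the following order. First fix $K$ so that the conditions on the $\xi_j$ in (\ref{adm}) hold for all small $\kappa$. Next fix $\delta$ so that the results of Sections 3 and 4 apply. Then fix $\kappa$ so small that $|m_j-\bar m_j|<\delta$ and that the leading terms below dominate their remainders. Finally, let $n$ be any integer so large that $\tau<\delta^4$, and that $1/n$, $1/\ell$ and the $o(1)$ terms of Proposition \ref{flux} are at most $\kappa^5$.

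We will apply Lemma \ref{top} to
$${\cal G}:={\cal E}-\sum_{i=0}^gF_i\cdot P_i .$$
For variations which fix the frame, Lemma \ref{var} gives
\begin{equation}\label{dG}
\dot{\cal G}=\sum_j\bigl(f_j-s_jF_{i(j)}\bigr)\cdot\dot T_j-\sum_{i=1}^g\dot F_i\cdot(P_i-P_0).
\end{equation}
Here $\dot T_j=\sqrt\tau\,\dot\xi_j+\dot h_js_je$, and $(f_j-s_jF_{i(j)})\cdot s_je=2\pi\tau(p_j+\OO(\kappa^5))$. Using (\ref{h}) and Proposition \ref{flux}, we obtain
\begin{equation}\label{dG2}
\frac{\dot{\cal G}}{2\pi\tau^2}=\sum_j\bigl(\ell\,G_j^m\dot m_j+G_j^\xi\cdot\dot\xi_j\bigr)-\sum_{i=1}^g\Bigl(\frac{\dot u_i}{\tau}\,e+\frac{\dot\eta_i}{\sqrt\tau}\Bigr)\cdot(P_i-P_0),
\end{equation}
where, with $s=s_j$ and with $l$ running over the site of $j$,
$$G_j^m=c_s\Bigl(p_j+\frac12\sum_{l\ne j}p_l\Bigr)+\OO(\kappa^5),\qquad G_j^\xi=\nabla_{\xi_j}U-s\,\eta_{i(j)}+\OO(\kappa^4).$$
We evaluate (\ref{dG2}) for the radial variation on each face.

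On a face $|p|=\kappa^4$, the value is
$$\ell\Bigl(\frac{c_s}2|p|^2+\frac{c_s}2\bigl({\textstyle\sum}p_j\bigr)^2+\OO(\kappa^9)\Bigr)>0 .$$

At a simple junction, $\nabla_{\xi_j}U=m_jA_s^{-1}\xi_j$. Also $(m_j-1)\eta_{i(j)}=\OO(\kappa^4)$, because $\eta_0=0$. Therefore
\begin{equation}\label{simple}
G_j^\xi=\bar m_jA_s^{-1}v_j+\OO(\kappa^4).
\end{equation}
So on the face $|v_j|=\kappa^3$, the value is $\bar m_j|v_j|_s^2+\OO(\kappa^7)$, which has the sign of $\bar m_j$.

At a terminal site, $m_j-\bar m_j$ and $\eta$ are $\OO(\kappa^2)$. By Lemma \ref{poly} and the rotational invariance of $U_0$, the value on the face $|v_s^\pm|=\kappa$ is
$$c_sD^2U_0(\zeta^*)[v_s^\pm,v_s^\pm]+\OO(\kappa^3),$$
which has the sign $\pm$.

Next consider the face $|\eta|=\kappa^2$. The radial variation moves the $\xi_j$ at the simple junctions by $\OO(\kappa^2)$. By (\ref{simple}), the first sum in (\ref{dG2}) is $\OO(n\kappa^5)$. For $i\ge1$, the $i$-th chain has $n-1$ simple junctions of each sign, so
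$$P_i^\Pi=n\bigl(\chi(e)-\chi(-e)\bigr)^\Pi+n\sqrt\tau\,\bigl((A_++A_-)\eta_i+\OO(\kappa^3)\bigr).$$
The terms of $P_i-P_0$ which are independent of $i$ drop out, since $\sum\eta_i=0$. The value is therefore
$$-n\Bigl(\sum_i\eta_i\cdot(A_++A_-)\eta_i+\OO(\kappa^5)\Bigr)<0 .$$

Finally, on the face $|u|=\kappa^2$, the first sum in (\ref{dG2}) is $\OO(n\ell\kappa^6)$. By (\ref{T}) and (\ref{h}), for $0\le i\le g$,
\begin{equation}\label{len}
P_i\cdot e=n_i\bigl(\gamma(e)+\gamma(-e)\bigr)+\tau\ell\bigl((c_++c_-)n_i\mu_i+\OO(n\kappa^4)\bigr).
\end{equation}
The choice (\ref{tau}) cancels the leading terms of the difference, leaving
$$(P_i-P_0)\cdot e=n\tau\ell\Bigl((c_++c_-)\bigl(u_i+{\textstyle\sum_l}u_l\bigr)+\OO(\kappa^4)\Bigr).$$
So the value is
$$-n\ell\Bigl((c_++c_-)\bigl(|u|^2+({\textstyle\sum_l}u_l)^2\bigr)+\OO(\kappa^6)\Bigr)<0 .$$

By Lemma \ref{top}, ${\cal G}$ has an interior critical point. We show that it gives the required surface.

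First hold the frame, $u$ and $\eta$ fixed. By Lemma \ref{poly}, the remaining variables, including $\theta_\pm$, are local coordinates for the collection of all $(m_j,\xi_j)$. By (\ref{T}) and (\ref{h}), the map from this collection to the collection of all $T_j$ is a local diffeomorphism. Thus the $\dot T_j$ in (\ref{dG}) are arbitrary, while $\dot F_i=0$. Hence
$$f_j=s_jF_{i(j)}\qquad\mbox{for all }j .$$
Each piece in a chain has one junction of each sign, so its fluxes add up to zero. The same is true of the terminal bubbles, because $\sum F_i=0$. By Lemma \ref{force}, all $\lambda_k$ vanish, and so $\Lambda\equiv-2$ on $\Sigma$.

By the second part of Lemma \ref{var}, formula (\ref{dG}) now holds at the critical point for all variations, including those of the frame. It reduces to
$$\sum_{i=1}^g\dot F_i\cdot(P_i-P_0)=0 .$$
The map from the frame, $u$ and $\eta$ to $(F_1,\dots,F_g)\in\R^{3g}$ is a submersion. Indeed, it has a smooth local section through any point: take $e$ to be the direction of $F_1+\dots+F_g$, complete $e$ smoothly to a frame, and read off $\tau$, $u$ and $\eta$. So the $\dot F_i$ are arbitrary, and (\ref{per}) holds.

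For every large $n$, we have obtained a smooth immersion of a closed surface of genus $g$ with $\Lambda\equiv-2$. Its two terminal bubbles are displaced from each other by $P_1$, and $|P_1|\to\infty$ by (\ref{len}).\qed

\begin{remark}{\rm
For $g=1$, the critical point equations of $U_0$ force $\zeta_0=\zeta_1$, where $U_0$ is not defined. This is why the construction gives no tori.}
\end{remark}

\section{Appendix}

We prove Lemma \ref{poly}. Put $\varpi:=\exp(2\pi\sqrt{-1}/g)$ and $\rho^2:=(g+1)/2$, so that $\zeta_k^*=\rho\varpi^k$ for $k\ge1$. Let
$$t_u:=\sum_{d=1}^{g-1}\frac{\varpi^{ud}}{1-\varpi^d}.$$
Pairing $d$ with $g-d$ gives $t_0=(g-1)/2$. Since $t_{u+1}-t_u=-\sum_{d=1}^{g-1}\varpi^{ud}$, we get $t_u=u-(g+1)/2$ for $1\le u\le g-1$. Hence, for $0\le p\le g-1$,
\begin{equation}\label{sum}
\sum_{d=1}^{g-1}\frac{1-\varpi^{(p+1)d}}{(1-\varpi^d)^2}=t_0+\dots+t_p=\frac{g-1}2-\frac{p(g-p)}2 .
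\end{equation}

The critical point equations of $U_0$ are
$$\overline{\zeta_k}+\sum_{l\ne k}\frac{\bar m_l}{\zeta_k-\zeta_l}=0,\qquad0\le k\le g .$$
At $\zeta^*$, the equation for $k=0$ holds because $\sum_{l=1}^g\varpi^{-l}=0$ when $g\ge2$. For $k\ge1$, the left side multiplied by $\zeta_k^*$ is $\rho^2+t_0-g=0$. So $\zeta^*$ is critical.

A vector $\dot\zeta$ lies in the kernel of the Hessian exactly when
\begin{equation}\label{lineq}
\overline{\dot\zeta_k}=\sum_{l\ne k}\bar m_l\,\frac{\dot\zeta_k-\dot\zeta_l}{(\zeta_k^*-\zeta_l^*)^2},\qquad0\le k\le g .
\end{equation}
Write $\dot\zeta_0=\rho b$ and $\dot\zeta_k=\rho\varpi^k\sum_pa_p\varpi^{pk}$ for $k\ge1$, with $p$ taken modulo $g$. Multiplying (\ref{lineq}) by $\bar m_k$ and summing over $k$ gives $\sum\bar m_k\dot\zeta_k=0$, that is, $b=a_{-1}$.

For $k\ge1$, multiply (\ref{lineq}) by $\zeta_k^*$ and compare the coefficients of $\varpi^{pk}$. By (\ref{sum}),
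$$\rho^2\,\overline{a_{-p}}+\Bigl(\rho^2+\frac{p(g-p)}2\Bigr)a_p=
\begin{cases}0,&0\le p\le g-2,\\ g\,b,&p=g-1.\end{cases}$$
For $p=g-1$, the coefficient of $a_p$ is $g$. Since $b=a_{-1}$, this equation gives $a_1=0$. Then $a_{-1}=0$ as well: for $g=2$ it is the same coefficient, and for $g\ge3$ we use the equation with $p=1$. Thus $b=0$.

For $2\le p\le g-2$, the equations for $p$ and $g-p$ give $|a_{-p}|=c|a_p|$ and $|a_p|=c|a_{-p}|$ with $c>1$, so $a_p=0$. The equation for $p=0$ says that $a_0$ is imaginary. Therefore $\dot\zeta\in\R\sqrt{-1}\,\zeta^*$. Conversely, this line lies in the kernel by rotational invariance.\qed

\end{document}
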